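\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=3.1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}

\title[Critical exponents of the anisotropic Bak--Sneppen model]
{Critical exponents and scaling limit of the one-dimensional anisotropic
Bak--Sneppen model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_t$ be the right endpoint of an avalanche at level $t$ in the one-sided
Bak--Sneppen model on $\mathbb Z$, and let $t_c$ be the critical level. We prove
that the critical tail is a pure power law,
\[
 \P(X_{t_c}\ge k)\sim ck^{-\alpha},\qquad 0.3<\alpha<0.3005 .
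\]
The known results were a lower bound of order $k^{-1/2}$ and the divergence of
the moment of order $1/3$. We also obtain exact asymptotics for the critical
duration, the correlation length and the probability of an infinite avalanche,
with exponents $\alpha/(2-\alpha)$, $1/(1-\alpha)$ and $\alpha/(1-\alpha)$, and
a scaling limit across the critical window.

After a change of time, the normalized tails follow a min-plus recursion, up to
an exponentially small error. We show that this recursion is a contraction
modulo dilations. Its fixed point determines $\alpha$, and a comparison
principle for Laplace transforms gives the numerical bounds.
\end{abstract}

\maketitle

\section{Introduction and main result}

In the Bak--Sneppen model \cite{BS}, the site of least fitness is repeatedly
refreshed together with some of its neighbours. Its avalanches are expected to
obey power laws at the critical level. We establish these laws for the
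anisotropic model on $\mathbb Z$, in which an update gives independent
$\operatorname{Exp}(1)$ fitnesses to the minimal site and to the site on its
right.

We use the setting of H\'enard \cite{H}. Initially every fitness exceeds $t$.
A $t$-avalanche begins with an update of the pair $\{0,1\}$ and stops when every
fitness exceeds $t$ again. It refreshes the sites $0,\dots,X_t$, and its
duration $D_t$ is its number of updates. Put
\[
 q_k(t)=\P(X_t\ge k),\qquad m(t)=\E[X_t],\qquad \theta(t)=\P(X_t=\infty),
\]
and $t_c=\sup\{t:m(t)<\infty\}$. For $0<t<t_c$, the correlation length is
defined by $1/\xi(t)=-\lim_k k^{-1}\log q_k(t)$.

The exponents come from the distributional equation
\begin{equation}\label{eq:rde}
 K\overset{\mathrm d}{=}V^{\nu/3}\,(K_1\diamond K_2).
\end{equation}
Here $K_1,K_2$ are copies of $K\ge0$ and $V$ is uniform on $(0,1)$. The
operation $\diamond$ is the sum with probability $2/3$ and the minimum with
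probability $1/3$. All these choices are independent.

\begin{theorem}[Critical exponents]\label{thm:main}
There is exactly one $\nu>0$ for which \eqref{eq:rde} has a solution of mean one
and finite variance, and this solution is unique. With $\alpha=1-1/\nu$ and
$\beta=\nu-1$,
\[
 \tfrac{10}{7}<\nu<1.4295,\qquad\text{hence}\qquad 0.3<\alpha<0.3005 .
\]
There are positive constants $\delta$, $c_1,\dots,c_4$ and $C_r$ with the
following properties.
\begin{enumerate}
\item[\rm(i)] As $t\uparrow t_c$, for every $r>\alpha$,
\[
 \xi(t)\sim c_1(t_c-t)^{-\nu},\qquad
 \E[X_t^r]\sim C_r(t_c-t)^{-\nu(r-\alpha)} .
\]
\item[\rm(ii)] As $k\to\infty$,
\begin{gather*}
 \P(X_{t_c}\ge k)=c_2k^{-\alpha}\bigl(1+O(k^{-\delta})\bigr),\qquad
 \P(X_{t_c}=k)\sim\alpha c_2k^{-1-\alpha},\\
 \P(D_{t_c}\ge k)\sim c_3k^{-\alpha/(2-\alpha)} .
\end{gather*}
\item[\rm(iii)] As $s\downarrow0$,
\[
 \theta(t_c+s)\sim c_4s^{\beta},\qquad
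 \E[X_{t_c+s};\,X_{t_c+s}<\infty]\sim\frac{\beta}{s}.
\]
\item[\rm(iv)] There is a continuous function $\mathcal F:\mathbb R\to(0,\infty)$
such that, locally uniformly in $s$,
\[
 k^{\alpha}\,\P\bigl(X_{t_c+sk^{-1/\nu}}\ge k\bigr)\longrightarrow\mathcal F(s).
\]
\end{enumerate}
\end{theorem}

We do not obtain a closed form for $\alpha$. The lower bound excludes the
natural guess $3/10$.

\smallskip\noindent
\emph{Predictions and earlier work.}
Maslov, De Los Rios, Marsili and Zhang \cite{MDMZ} found the exact equation for
the law of $X_t$. From numerical integration and scaling assumptions they
predicted $\alpha=0.299(3)$, $\beta=0.427(6)$ and a duration tail exponent
$0.176(2)$. The amplitude $\beta$ in (iii) was predicted by Maslov \cite{M},
also under a scaling assumption. Theorem~\ref{thm:main} confirms these
predictions.

The rigorous theory of avalanches goes back to Meester and Znamenski \cite{MZ}.
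The closest result to ours is \cite[Theorem~1.1]{H}, which gives
$m(t)\sim2/(t_c-t)$, $\theta(t_c)=0$ and the one-sided estimates
\[
 q_k(t_c)\ge ck^{-1/2},\qquad \E[X_{t_c}^{1/3}]=\infty,\qquad
 \theta(t_c+s)\ge cs .
\]
It gives no polynomial upper bound at $t_c$, and it leaves the existence of the
exponent open. The companion paper \cite{Hd} proves sharpness for the isotropic
model on $\mathbb Z^d$. The exponents of that model are not addressed here.

\smallskip\noindent
\emph{From avalanches to a min-plus recursion.}
As in \cite{H}, we study the probability law $p_k=q_k/m$. In the time
$\tau=\frac12\int_0^tm$, it solves
\begin{equation}\label{eq:flow}
 \dot\mu=2\,\mu*\mu+\mu\wedge\mu-3\mu
\end{equation}
up to a relative error $e^{-\tau}$. Here $\mu\wedge\mu$ is the law of the
minimum of two independent samples. Equation \eqref{eq:flow} is a
continuous-time version of the recursion for distances in the random
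series-parallel graph of Hambly and Jordan \cite{HJ}, also known as Pemantle's
min-plus tree \cite{AC}. Growth rates for that recursion are studied in
\cite{CDDS,DHLZ}. For related recursions with multiplicative noise, convergence
to a fixed point is proved in \cite{KKT}. We use no result from these papers.

We need convergence at an exponential rate. When written for integrated
distribution functions, the linearization of \eqref{eq:flow} preserves
positivity and contains a regeneration term. The drift and minorization
argument behind Harris' theorem (see \cite{HM}) then shows that only the
dilation mode survives.

\smallskip\noindent
\emph{Crossing the critical level.}
The contraction describes $X_t$ as $t\uparrow t_c$. The tail equations are
triangular, so a Gronwall estimate carries this description through the
critical window. To treat durations we tag each update with a small
probability, as with the ghost field of percolation theory \cite{AB}. This
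changes only the initial condition of the tail system.

Section~\ref{sec:reduction} derives the min-plus evolution, and
Section~\ref{sec:contraction} proves the contraction.
Sections~\ref{sec:sub}, \ref{sec:crit} and~\ref{sec:post} treat the
subcritical, critical and postcritical regimes. Section~\ref{sec:value} bounds
$\nu$. The positive constants $c,C,\delta$ may change from line to line.

\section{The tail system as a min-plus evolution}\label{sec:reduction}

We rely on three facts from \cite{H}.

\smallskip\noindent
(H1) \cite[Section~2]{H}. Almost surely, $D_t<\infty$ if and only if
$X_t<\infty$. The avalanches can be coupled increasingly in $t$, with $X_0=1$,
as follows. When $X_t=x<\infty$, each site $u\in\{0,\dots,x\}$ triggers at rate
one a \emph{graft}, that is, an independent $t$-avalanche started at $u$. If
the graft has endpoint $u+X'$, then $x$ becomes $\max\{x,u+X'\}$. Writing
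$Q_k=q_1+\dots+q_k$, the resulting crossing rates give
\begin{equation}\label{eq:tail}
 q_k'=\sum_{u=1}^{k-1}q_uq_{k-u}-q_k(Q_k-1),\qquad k\ge1 .
\end{equation}

\noindent
(H2) \cite[Propositions~3.2 and~3.3]{H}. One has $0<t_c<\infty$ and
$m(t)\to\infty$ as $t\uparrow t_c$. For $t<t_c$, the variable $X_t$ has an
exponential moment, and $m'=\frac12m^2+m-\frac12\sum_kq_k^2$.

\smallskip\noindent
(H3) \cite[Proposition~4.7]{H}. For each $t\ge0$ there is a probability measure
$\rho_t$ on $[0,1]$ such that $q_k(t)=\int z^{k-1}\rho_t(dz)$ for all $k\ge1$.

\smallskip
By (H3), the limit defining $\xi(t)$ exists, and $e^{-1/\xi(t)}$ is the largest
point of the support of $\rho_t$. Below $t_c$, (H2) and the bound
$0\le q_k'\le\sum_uq_uq_{k-u}$ allow us to sum \eqref{eq:tail} against any
polynomial in $k$.

For $t<t_c$ put $\tau=\frac12\int_0^tm$, and denote $d/d\tau$ by a dot. Let
$K,K'$ be independent with law $p=(q_k/m)_{k\ge1}$, and let $a=\E K$.

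\begin{lemma}[Change of time]\label{lem:time}
The time $\tau$ ranges over $[0,\infty)$, and for some $c_0>0$,
\begin{equation}\label{eq:m}
 e^\tau\le m=c_0e^{\tau}\bigl(1+O(e^{-\tau})\bigr),\qquad
 t_c-t=\frac2m\bigl(1+O(e^{-\tau})\bigr).
\end{equation}
Moreover,
\begin{equation}\label{eq:p}
 \dot p=2\,p*p+p\wedge p-3p+e,\qquad |e_k|\le p_k/m .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma=\sum_kp_k^2$. Since $q_k\le1$, both $p_k$ and $\Sigma$ lie in
$[0,1/m]$. By (H2),
\[
 \dot m/m=1+2/m-\Sigma\in[1,\,1+2/m].
\]
As $m\to\infty$, this forces $\tau\to\infty$ and gives the estimates on $m$.
The last estimate in \eqref{eq:m} follows from $dt=2\,d\tau/m$.

Put $F_k=Q_k/m$. Equation \eqref{eq:tail} gives
$\dot p_k=2(p*p)_k-2p_kF_k-p_k+\Sigma p_k$. Also
\[
 (p\wedge p)_k=(1-F_k+p_k)^2-(1-F_k)^2=2p_k-2p_kF_k+p_k^2 .
\]
Hence \eqref{eq:p} holds with $e_k=p_k(\Sigma-p_k)$.
\end{proof}

In particular,
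\begin{equation}\label{eq:adot}
 \bigl|\dot a-a-\E[K\wedge K']\bigr|\le a/m .
\end{equation}

\begin{lemma}[Uniform moments]\label{lem:moments}
With $C_0=3e^3$, one has $\E K^j\le j!\,C_0^{j-1}a^j$ for all $t<t_c$ and
$j\ge1$.
\end{lemma}

\begin{proof}
Let $a_j=\E K^j$ and $j\ge2$. Since $\E(K\wedge K')^j\le a_1a_{j-1}$,
\eqref{eq:p} gives
\[
 \dot a_j\le(1+1/m)a_j+3\sum_{i=1}^{j-1}\binom ji a_ia_{j-i}.
\]
Put $I=\int_0^\tau m^{-1}\le1$ and $b_j=e^{-3(j-1)I}a_j/(j!\,a^j)$. Using
$\dot a/a\ge1-1/m$ and $j+1\le3(j-1)$, we obtain
\[
 \dot b_j\le-(j-1)b_j+3\sum_{i=1}^{j-1}b_ib_{j-i}.
\]
As $b_1=1$ and $b_j(0)=1/j!$, induction gives $b_j\le3^{j-1}$.
\end{proof}

\section{Contraction of the min-plus flow}\label{sec:contraction}

In this section $\mu_\tau$ solves the unperturbed equation \eqref{eq:flow}. The
variables $K,K'$ are independent with law $\mu_\tau$, and $a(\tau)$ and
$F_\tau$ are their mean and distribution function.

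The operations $*$ and $\wedge$ are bounded and bilinear on the Banach space of
signed measures on $[0,\infty)$ with norm $\|\mu\|=\int(1+x)\,d|\mu|$. The same
is true with the weight $1+x^2$. Thus \eqref{eq:flow} has a unique local
solution $S_\tau\mu_0$, which is $C^1$ in $\mu_0$. By Duhamel's formula
\begin{equation}\label{eq:duhamel}
 \mu_\tau=e^{-3\tau}\mu_0
 +\int_0^\tau e^{-3(\tau-u)}(2\mu_u*\mu_u+\mu_u\wedge\mu_u)\,du,
\end{equation}
probability measures are preserved. For these,
\begin{equation}\label{eq:flowmom}
 \dot a=a+\E[K\wedge K']\in[a,2a],\qquad
 \frac{d}{d\tau}\E K^2\le\E K^2+5a^2,
\end{equation}
so the solution is global. The flow commutes with dilations.

Let $\widehat S_\tau\mu$ be $S_\tau\mu$ dilated to have mean one. For $R\ge5$,
let $\mathcal P_R$ be the set of laws on $[0,\infty)$ with mean one and second
moment at most $R$. By \eqref{eq:flowmom}, the ratio $\E K^2/a^2$ has
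derivative at most $5-\E K^2/a^2$. So $\widehat S_\tau$ is a semigroup on
$\mathcal P_R$. Define
\[
 U_\mu(x)=\int(x-y)_+\,\mu(dy),\qquad
 d(\mu,\mu')=\sup_{x\ge0}|U_\mu(x)-U_{\mu'}(x)| .
\]
By uniform integrability, $(\mathcal P_R,d)$ is compact and $d$ metrizes weak
convergence on it.

\begin{theorem}[Contraction]\label{thm:contraction}
For each $R\ge5$ there are $C,\delta>0$ such that
\[
 d(\widehat S_\tau\mu,\widehat S_\tau\mu')\le Ce^{-\delta\tau}d(\mu,\mu'),
 \qquad \mu,\mu'\in\mathcal P_R,\quad\tau\ge0 .
\]
\end{theorem}

Until the end of the proof, $\mu_0\in\mathcal P_R$ and constants depend only on
$R$. The Paley--Zygmund inequality gives
\begin{equation}\label{eq:PZ}
 \P\bigl(K>a(\tau)/2\bigr)\ge1/(4R).
\end{equation}

\begin{lemma}[Lower tail]\label{lem:lower}
For $0\le u\le\tau$, one has
$F_\tau\bigl(\tfrac12e^{-2u}a(\tau)\bigr)\le4Re^{-u}$.
\end{lemma}

\begin{proof}
For fixed $x$, we have $\dot F=2F*\mu-F^2-F\le-F(1-F)$. Hence $F/(1-F)$ decays
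at rate at least one. At $x=a(\tau-u)/2$ and time $\tau-u$, it is at most $4R$
by \eqref{eq:PZ}. Finally, $a(\tau-u)\ge e^{-2u}a(\tau)$.
\end{proof}

\subsection{The linearized equation}
Consider bounded c\`adl\`ag functions $f$ on $[0,\infty)$, with the supremum
norm and the convention $f(0-)=0$. Put
\[
 \mathcal A_\tau f(x)=4\int_{[0,x]}f(x-y)\,\mu_\tau(dy)
 +\int_{[0,x]}\bigl(f(y)+f(y-)\bigr)\mu_\tau(dy)-(2F_\tau(x)+1)f(x),
\]
and $\mathcal B_\tau=\mathcal A_\tau-\dot a/a$. These operators are uniformly
bounded and norm-continuous in $\tau$, and $\mathcal B_\tau+5$ preserves
positivity. So the propagator $T_{u,\tau}$ of $\dot f=\mathcal B_\tau f$
preserves positivity.

Let $\Gamma_\tau(x)=\E[K;K\le x]$ and $G_\tau=\Gamma_\tau/a(\tau)$. Separating
the cases $K\le K'$ and $K'<K$ gives
\begin{equation}\label{eq:minmax}
 \E[K\wedge K';\,K\vee K'\le x]
 =\int_{[0,x]}\bigl(\Gamma(y)+\Gamma(y-)\bigr)\mu(dy).
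\end{equation}
Moreover,
\begin{align*}
 \E[K+K';\,K+K'\le x]&=2\,\Gamma*\mu(x),\\
 \E[K\wedge K';\,K\wedge K'\le x]
 &=2\Gamma(x)-\E[K\vee K';\,K\vee K'\le x]\\
 &=2\Gamma(x)-2F(x)\Gamma(x)+\E[K\wedge K';\,K\vee K'\le x].
\end{align*}
Thus \eqref{eq:flow} yields $\dot\Gamma=\mathcal A\Gamma$, that is,
$T_{u,\tau}G_u=G_\tau$. This is the dilation mode. We show that it attracts
every solution.

\begin{proposition}\label{prop:linear}
For every bounded c\`adl\`ag $f$ and every $\tau\ge0$,
\[
 \inf_{c\in\mathbb R}\|T_{0,\tau}f-cG_\tau\|_\infty
 \le Ce^{-\delta\tau}\|f\|_\infty .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: drift.}
Choose $u_0$ with $4Re^{-u_0}=1/8$, and let $\tau\ge u_0$. By
Lemma~\ref{lem:lower}, $F_\tau(x)>1/4$ implies $G_\tau(x)\ge e^{-2u_0}/16$.
With $M=48e^{2u_0}$, it follows that
\[
 \mathcal B_\tau\one\le4F_\tau-2\le-1+MG_\tau .
\]
So, for $\tau\ge u\ge u_0$, the function
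$e^{-(\tau-u)}+M(1-e^{-(\tau-u)})G_\tau$ is a supersolution. Hence
\begin{equation}\label{eq:drift}
 T_{u,u+L}\one\le e^{-L}+MG_{u+L},\qquad u\ge u_0,\quad L\ge0 .
\end{equation}

\smallskip\noindent
\emph{Step 2: minorization.}
Fix $L\ge1$ so large that $\varepsilon:=8Re^{2-L}\le1/(16M)$. Let $u\ge u_0$
and $x_0=8Re^2a(u)$. Write $f_v=T_{u,v}f$, and define the positive linear
functional
\[
 \Lambda(f)=e^{-5L}\int_u^{u+1}\!\int_{[0,x_0]}
 \bigl(f_v(y)+f_v(y-)\bigr)\mu_v(dy)\,dv .
\]
If $f\ge0$ and $x\ge x_0$, then $\dot f_v(x)+5f_v(x)$ is at least the inner
integral. So $f_{u+L}(x)\ge\Lambda(f)$. For $x<x_0$, we have
$G_{u+L}(x)\le x_0/a(u+L)\le\varepsilon$. Therefore
\begin{equation}\label{eq:minor}
 T_{u,u+L}f\ge\Lambda(f)\,(G_{u+L}-\varepsilon)\qquad\text{for }f\ge0 .
\end{equation}
For $v\in[u,u+1]$ we have $x_0\ge8Ra(v)$. By \eqref{eq:PZ} and Markov's
inequality, $\mu_v$ gives mass at least $1/(8R)$ to $(a(v)/2,x_0]$. Then
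\eqref{eq:minmax} shows that
\[
 \Lambda(G_u)\ge\kappa:=\tfrac12(8R)^{-2}e^{-5L}.
\]

\smallskip\noindent
\emph{Step 3: iteration.}
Suppose that $|f-cG_u|\le AG_u+B$ for some $c\in\mathbb R$ and $A,B\ge0$.
Subtracting $cG_u$, we may take $c=0$. The functions $f_\pm=AG_u+B\pm f$ are
nonnegative, and $\Lambda(f_+)+\Lambda(f_-)\ge2\kappa A$. By symmetry, assume
$\Lambda(f_+)\ge\kappa A$. Write $T=T_{u,u+L}$ and $G=G_{u+L}$. Applying
\eqref{eq:minor} to $f_+$ and positivity to $f_-$ gives
\[
 -(1-\kappa)AG-\kappa\varepsilon A-B\,T\one\le Tf\le AG+B\,T\one .
\]
By \eqref{eq:drift}, $|Tf-\frac12\kappa AG|\le A'G+B'$, where
\[
 A'=(1-\kappa/2)A+MB,\qquad B'=\kappa\varepsilon A+e^{-L}B .
\]
Since $4M\varepsilon\le1/4$ and $e^{-L}\le1/2$,
\[
 A'+4MB'\le(1-\kappa/4)(A+4MB).
\]
Start at time $u_0$ with $A=0$ and $B=\|T_{0,u_0}f\|_\infty$, and iterate. The
propagator is bounded over time intervals of bounded length, which handles the
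intermediate times.
\end{proof}

\subsection{The fixed point}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
For $w\in[0,1]$, let $\mu_\tau^w=S_\tau((1-w)\mu+w\mu')$, and let $U=U^w_\tau$
be the corresponding integrated distribution function. The initial law belongs
to $\mathcal P_R$. The function $W=\partial_wU$ is bounded and continuous, with
$W(0)=0$ and $W(\infty)=-\partial_wa$. Differentiate
\[
 \dot U(x)=2\,U*\mu(x)-\int_0^xF^2\,dy-U(x)
\]
in $w$, and use $\int_0^xFW'\,dy=F(x)W(x)-\int_{[0,x]}W\,d\mu$. This gives
$\dot W=\mathcal AW$. Hence
\[
 f:=W_\tau/a(\tau)=T_{0,\tau}(U_{\mu'}-U_\mu).
\]

The normalized law has integrated distribution function $U(ax)/a$, which is
Lipschitz in $w$. Since $yF(y)-U(y)=\Gamma(y)$, its right derivative in $w$ is
\[
 f(y)-f(\infty)G(y)\quad\text{or}\quad f(y)-f(\infty)G(y-),\qquad y=ax,
\]
according to the sign of $\partial_wa$. As $f$ is continuous and $G(\infty)=1$,
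both expressions are at most $2\|f-cG\|_\infty$ in absolute value, for any $c$.
Apply Proposition~\ref{prop:linear} and integrate over $w$.
\end{proof}

\begin{corollary}\label{cor:fixed}
Exactly one law $\Phi$ of mean one and finite variance is fixed by all the maps
$\widehat S_\tau$. Put $\nu=1+\E_\Phi[K\wedge K']>1$. Then $S_\tau\Phi$ is the
dilation of $\Phi$ by $e^{\nu\tau}$, and $F_\Phi(x)\le C\sqrt x$. The pair
$(\nu,\Phi)$ is the only solution of \eqref{eq:rde} of mean one and finite
variance.
\end{corollary}

\begin{proof}
For large $L$, the map $\widehat S_L$ has a unique fixed point $\Phi$ in
$\mathcal P_5$. It is fixed by every $\widehat S_\tau$, because these maps
commute. Theorem~\ref{thm:contraction} gives uniqueness in every
$\mathcal P_R$. The growth rate comes from \eqref{eq:flowmom}, and the bound on
$F_\Phi$ from Lemma~\ref{lem:lower}.

Dilate \eqref{eq:duhamel} by $e^{-\nu\tau}$ and let $\tau\to\infty$. This gives
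\eqref{eq:rde}, since $V^{\nu/3}$ has the law of $e^{-\nu Y}$ with
$Y\sim\operatorname{Exp}(3)$. Conversely, let $(\nu',\mu)$ solve
\eqref{eq:rde}. Splitting according to whether $Y>\tau$ shows that the
dilations of $\mu$ by $e^{\nu'\tau}$ solve \eqref{eq:duhamel}. So $\mu$ is
fixed by $\widehat S_\tau$, whence $\mu=\Phi$ and $\nu'=\nu$.
\end{proof}

From now on, $\sigma=1/\nu=1-\alpha$ and $\beta=\nu-1=\alpha\nu$.

\section{Subcritical profile and correlation length}\label{sec:sub}

We return to the avalanche, so that $K$ has law $p=(q_k/m)$ and $a=\E K$.

\begin{proposition}[Subcritical profile]\label{prop:profile}
There is $a_0>0$ such that, as $t\uparrow t_c$,
\begin{gather}
 a(t)=a_0(t_c-t)^{-\nu}\bigl(1+O((t_c-t)^\delta)\bigr),\label{eq:a}\\
 \sup_{x\ge0}\bigl|\P(K\le ax)-F_\Phi(x)\bigr|=O\bigl((t_c-t)^\delta\bigr).
 \label{eq:kolm}
\end{gather}
Moreover, $1-F_\Phi(x)=\int e^{-\lambda x}\pi_*(d\lambda)$ for a probability
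measure $\pi_*$ on $(0,\infty)$.
\end{proposition}

\begin{proof}
Let $\hat p_\tau$ be the law of $K/a$. By Lemma~\ref{lem:moments}, it lies in
$\mathcal P_R$ with $R=2C_0$. Fix $L$ such that $\widehat S_L$ contracts
$\mathcal P_R$ by a factor $1/2$.

Given $\tau$, change the unit of length so that $a(\tau)=1$. On $[\tau,\tau+L]$
we compare $p$ with the solution of \eqref{eq:flow} started from $p_\tau$. By
\eqref{eq:adot} and \eqref{eq:flowmom}, both have means in $[1,e^{3L}]$. Their
norms are therefore bounded, and the error in \eqref{eq:p} has norm at most
$Ce^{-\tau}$. Gronwall's inequality gives
$\|p_{\tau+L}-S_Lp_\tau\|\le Ce^{-\tau}$. Normalizing the means, we get
$d(\hat p_{\tau+L},\widehat S_L\hat p_\tau)\le Ce^{-\tau}$, and so
\[
 d(\hat p_{\tau+L},\Phi)\le\tfrac12d(\hat p_\tau,\Phi)+Ce^{-\tau}.
\]
It follows that $d(\hat p_\tau,\Phi)\le Ce^{-\delta\tau}$.

The quantity $\E_\mu[K\wedge K']=\int(x-U_\mu(x))\,\mu(dx)$ is $2$-Lipschitz
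for $d$, as one sees by changing the two laws one at a time. Thus
\eqref{eq:adot} gives $\dot a/a=\nu+O(e^{-\delta\tau})$. Integration and
\eqref{eq:m} prove \eqref{eq:a}.

By (H3), $\P(K>k)=\int z^k\,\frac{\rho_t(dz)}{m(1-z)}$. Substituting
$z=e^{-\lambda/a}$, we can write
\begin{equation}\label{eq:mix}
 \P(K>k)=\int e^{-\lambda k/a}\,\pi_t(d\lambda),\qquad k\ge1,
\end{equation}
where $\pi_t$ is a probability measure on $[a/\xi,\infty]$. Any weak limit
point $\pi_*$ on $[0,\infty]$ represents $1-F_\Phi$ on $(0,\infty)$. It charges
neither $0$ nor $\infty$, because $F_\Phi(\infty)=1$ and $F_\Phi(0+)=0$.

In particular $F_\Phi$ is concave, so $F_\Phi(x+y)-F_\Phi(x)\le C\sqrt y$.
Comparing difference quotients of $U$ with step $y$ bounds the left side of
\eqref{eq:kolm} by $C\sqrt y+2d(\hat p_\tau,\Phi)/y$. Take
$y=d(\hat p_\tau,\Phi)^{2/3}$.
\end{proof}

Let $\phi=F_\Phi'$ and $\ell_*=\min\operatorname{supp}\pi_*$. Then
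$\E_\Phi e^{\ell K}$ is finite for $\ell<\ell_*$ and infinite for
$\ell>\ell_*$. Lemma~\ref{lem:moments} shows that $\ell_*>0$.

\begin{proposition}[Correlation length]\label{prop:xi}
As $t\uparrow t_c$, one has $\xi(t)\sim a(t)/\ell_*$.
\end{proposition}

\begin{proof}
By \eqref{eq:mix}, $\P(K>k)\le e^{-k/\xi}$. Passing to the limit gives
$\limsup a/\xi\le\ell_*$.

For the converse, fix $\ell_1<\ell_*$ and put $M=1+\E_\Phi e^{\ell_1K}$. We
claim that there is $\varepsilon\in(0,1]$ such that, for $t$ near $t_c$ and
$0\le\ell\le\ell_1$,
\begin{equation}\label{eq:improve}
 \E e^{\ell K/a}\le M\quad\Longrightarrow\quad
 \E e^{(\ell+\varepsilon)K/a}\le M+1 .
\end{equation}
We adapt the generating-function estimate of \cite[Proposition~3.3]{H}. By
\eqref{eq:a}, there is a constant $b>1$ such that $t_0=t_c-b(t_c-t)$ satisfies
$(\ell_1+1)a(t_0)/a(t)\le1/(2C_0)$ for all $t$ near $t_c$. Keeping $a=a(t)$
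fixed, put
\[
 \Psi_N(u)=\sum_{k\le N}(e^{\varepsilon k/a}-1)e^{\ell k/a}q_k(u),
 \qquad t_0\le u\le t .
\]
Lemma~\ref{lem:moments} at level $t_0$ and the bound
$e^{\varepsilon y}-1\le\varepsilon e^y$ give
$\Psi_N(t_0)\le2\varepsilon m(t)$. The hypothesis in \eqref{eq:improve} gives
$\sum_ke^{\ell k/a}q_k(u)\le Mm(t)$. Dropping the loss term in \eqref{eq:tail},
we obtain
\[
 \Psi_N'\le2Mm(t)\Psi_N+\Psi_N^2 .
\]
Since $m(t)(t-t_0)\le3b$, the choice $\varepsilon=\frac14e^{-3b(2M+1)}$ keeps
$\Psi_N$ below $m(t)$ on $[t_0,t]$. Letting $N\to\infty$ proves
\eqref{eq:improve}.

Now suppose that $\ell\le\ell_1$ and $\limsup\E e^{\ell K/a}<M$. Put
$\ell'=\min\{\ell+\varepsilon/2,\ell_1\}$. By \eqref{eq:improve} and uniform
integrability, $\E e^{\ell'K/a}\to\E_\Phi e^{\ell'K}<M$. Starting from
$\ell=0$, we reach $\ell_1$ in finitely many steps. Thus $a/\xi\ge\ell_1$ near
$t_c$.
\end{proof}

\section{Critical tails}\label{sec:crit}

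\subsection{Tagged avalanches}
Tag each update independently with probability $h\in[0,1)$. Let $J_t$ be the
indicator that the $t$-avalanche contains a tagged update. Set $X_t^h=X_t$ if
$J_t=0$, and $X_t^h=\infty$ otherwise.

The tags are independent of the fitnesses, and each graft carries its own tags.
So $X^h$ obeys the grafting rule of (H1), with grafts distributed as $X_t^h$.
Its tails $q_k^h$ therefore solve \eqref{eq:tail}. Only the initial condition
changes, to $q^h_k(0)=h$ for $k\ge2$. Write $Q_k^h=q_1^h+\dots+q_k^h$ and, for
$t\le t_c$,
\[
 \theta_h(t)=\P(J_t=1)=1-\E[(1-h)^{D_t}].
\]
By \eqref{eq:m}, there is $d_0>0$ such that
\[
 \mathcal D(t):=\exp\int_0^t(m+1)=e^{2\tau+t}\sim d_0(t_c-t)^{-2}.
\]

\begin{lemma}\label{lem:tags}
For $t<t_c$ and $k\ge0$, with $C$ independent of $h$, $t$ and $k$,
\begin{gather*}
 h\mathcal D(t)\exp\bigl(-Ch(t_c-t)^{-1-\nu}\bigr)\le\theta_h(t)
 \le h\mathcal D(t),\\
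 0\le Q_k(t)+k\theta_h(t)-Q_k^h(t)\le Ch(t_c-t)^{-2-\nu}.
\end{gather*}
\end{lemma}

\begin{proof}
Put $y(t)=\E[(X_t+1)J_t]$. Below $t_c$ all moments of $X_t$ are finite, so we
may use the compensation formula. An untagged avalanche becomes tagged at rate
$(X_t+1)\theta_h$. Hence $\theta_h'=\theta_h(m+1-y)$, an identity that appears
in \cite{M}. Thus
\[
 \theta_h(t)=h\mathcal D(t)\exp\Bigl(-\int_0^ty\Bigr).
\]
Also $q_k+\theta_h-q_k^h=\P(J_t=1,X_t\ge k)$, and the sum of these terms over
$k$ is at most $y$. So both assertions follow from
$y\le Ch(t_c-t)^{-2-\nu}$, which we now prove.

A graft $(X',J')$ at $u$ increases $(X+1)J$ by at most
$(X+1)J'+(J+J')(u+X'-X)_+$. Put $\gamma(x,x')=\sum_{j=0}^x(x'-j)_+$. Then
\[
 \gamma(x,x')+\gamma(x',x)=xx'+\max\{x,x'\}\le(x+1)(x'+1).
\]
Summing over $u$ and exchanging the two independent copies, we find
\[
 y'\le\theta_h\,\E(X_t+1)^2+(m+1)y .
\]
Now $\theta_h\le h\mathcal D$, and $\E(X_t+1)^2\le8ma\le C(t_c-t)^{-1-\nu}$ by
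\eqref{eq:a}. Hence $(y/\mathcal D)'\le Ch(t_c-t)^{-1-\nu}$. Since $y(0)=2h$,
integration gives the required bound.
\end{proof}

\subsection{The critical window}
For real $n\to\infty$ and $\eta\in\{0,1\}$, set
\[
 h=\eta\,n^{-1-\sigma},\qquad
 Q^{n,\eta}(x,s)=n^{-\sigma}Q^h_{\lfloor nx\rfloor}(t_c+sn^{-\sigma}).
\]

\begin{proposition}[Scaling limit]\label{prop:window}
The functions $Q^{n,\eta}$ converge, uniformly on compact subsets of
$[0,\infty)\times\mathbb R$, to a limit $Q^\eta$. One has
\begin{equation}\label{eq:Qneg}
 Q^0(x,s)=\frac2{|s|}F_\Phi\bigl(x|s|^\nu/a_0\bigr)\qquad\text{for }s<0,
\end{equation}
and $Q^{n,0}(1,0)=Q^0(1,0)+O(n^{-\delta})$ with $Q^0(1,0)>0$.
\end{proposition}

\begin{proof}
Fix $x_0,s_1>0$, and let $\|\cdot\|$ now denote the supremum over
$x\in[0,x_0]$. Constants may depend on $x_0$ and $s_1$.

\smallskip\noindent
\emph{Step 1: stability.}
Summing \eqref{eq:tail} gives
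\[
 Q_k'=\sum_{u+v\le k}q_uq_v-\tfrac12Q_k^2+Q_k-\tfrac12\sum_{j\le k}q_j^2,
\]
and likewise with tags. So $Q=Q^{n,\eta}$ satisfies
\begin{equation}\label{eq:Qeq}
 \partial_sQ=Q*dQ-\tfrac12Q^2+E,\qquad 0\le E\le n^{-\sigma}Q .
\end{equation}
Let $\widetilde Q=Q^{n',\eta}$, with error term $\widetilde E$. Put
$\Delta=Q-\widetilde Q$ and $H(s)=\frac12(Q+\widetilde Q)(x_0,s)$. Then
\[
 \partial_s\Delta+H\Delta=\Delta*(dQ+d\widetilde Q)
 +\bigl(H-\tfrac12(Q+\widetilde Q)\bigr)\Delta+E-\widetilde E .
\]
On $[0,x_0]$, the first two terms on the right add up to at most $2H\|\Delta\|$
in absolute value. Gronwall's inequality gives
\begin{equation}\label{eq:stab}
 \|\Delta(s)\|\le\exp\Bigl(\int_{s_0}^sH\Bigr)
 \Bigl(\|\Delta(s_0)\|+\int_{s_0}^s\|E-\widetilde E\|\Bigr),\qquad s\ge s_0 .
\end{equation}

\smallskip\noindent
\emph{Step 2: negative $s$.}
For $\eta=0$ and $s<0$, convergence to \eqref{eq:Qneg} follows from
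\eqref{eq:m} and Proposition~\ref{prop:profile}. At $s=-1$ the error is
$O(n^{-\delta})$, uniformly in $x$. For $b\ge1$, Lemma~\ref{lem:tags} then
gives
\begin{equation}\label{eq:init}
 \limsup_{n}\bigl\|Q^{n,\eta}(x,-b)-Q^0(x,-b)-\eta d_0b^{-2}x\bigr\|
 \le Cb^{-2-\nu}.
\end{equation}
It also gives, uniformly for $s\in[-b,-1]$,
\begin{equation}\label{eq:upper}
 Q^{n,\eta}(x,s)\le Q^{n,0}(x,s)+\frac{Cx}{s^2}
 \le\frac{2+o(1)}{|s|}+\frac{Cx}{s^2}.
\end{equation}
In both bounds $C$ is independent of $b$.

\smallskip\noindent
\emph{Step 3: a bound across $s=0$.}
By \eqref{eq:upper} and \eqref{eq:Qneg}, $\limsup_nQ^{n,\eta}(\varepsilon,-1)$
tends to zero with $\varepsilon$. By \eqref{eq:Qeq},
$\partial_sQ\le\frac12Q^2+Q$. We can therefore fix $\varepsilon>0$ such that
$Q^{n,\eta}(\varepsilon,s)\le1$ for $s\in[-1,s_1]$ and all large $n$. Since
$q_k^h$ is non-increasing in $k$, this implies
$Q^{n,\eta}(x_0,s)\le1+2x_0/\varepsilon$ on the same interval.

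\smallskip\noindent
\emph{Step 4: convergence.}
By Step 3 and \eqref{eq:upper},
$\limsup_{n,n'}\exp\int_{-b}^{s_1}H\le Cb^2$. For fixed $b$, the error terms
tend to zero. Thus \eqref{eq:stab} and \eqref{eq:init} give
\[
 \limsup_{n,n'\to\infty}\ \sup_{-b\le s\le s_1}\|\Delta(s)\|\le Cb^{-\nu}.
\]
As $b$ is arbitrary, the family is Cauchy on compact sets. For $\eta=0$, apply
\eqref{eq:stab} with $s_0=-1$ and let $n'\to\infty$ to get the rate
$O(n^{-\delta})$. Finally, $Q^0(1,0)\ge Q^0(1,-1)>0$.
\end{proof}

\subsection{Range and duration}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(ii)}]
Taking $n=k$ gives $Q_k(t_c)=Q^0(1,0)k^\sigma(1+O(k^{-\delta}))$, where we may
assume $\delta<1$. By monotonicity,
\begin{equation}\label{eq:sandwich}
 \frac{Q_{k+j}-Q_k}{j}\le q_k\le\frac{Q_k-Q_{k-j}}{j}.
\end{equation}
The choice $j=\lfloor k^{1-\delta/2}\rfloor$ proves the estimate on $q_k(t_c)$,
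with $c_2=\sigma Q^0(1,0)$. By (H3), $q_k-q_{k+1}$ is also non-increasing. The
same argument therefore gives the asymptotics of $\P(X_{t_c}=k)$.

Now take $h=n^{-1-\sigma}$. At level $t_c$ we have
$\theta_h\le q_k^h\le\theta_h+q_k$. Sum over $k\le nx$ and use
$Q^0(x,0)=Q^0(1,0)x^\sigma$. Every limit point of $n^\alpha\theta_h(t_c)$ then
lies in
\[
 \bigl[\,x^{-1}Q^1(x,0)-Q^0(1,0)x^{-\alpha},\ x^{-1}Q^1(x,0)\,\bigr].
\]
The length of this interval tends to zero as $x\to\infty$. So
$n^\alpha\theta_h(t_c)$ has a finite limit. The limit is positive, since
Lemma~\ref{lem:tags} gives
$\theta_h(t_c)\ge\theta_h(t_c-n^{-\sigma})\ge cn^{-\alpha}$. As
$1+\sigma=2-\alpha$, we have shown that
\[
 \sum_{k\ge0}(1-h)^k\,\P(D_{t_c}>k)=\frac{\theta_h(t_c)}h
 \sim c\,h^{\alpha/(2-\alpha)-1}\qquad(h\downarrow0).
\]
Karamata's Tauberian theorem for power series with monotone coefficients
\cite[Section~XIII.5, Theorem~5]{F} gives the duration tail.
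\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(iv)}]
By (H3), $Q_k=\int\frac{1-z^k}{1-z}\rho_t(dz)$ is the value at $k$ of a
Bernstein function. Finite pointwise limits of Bernstein functions are
Bernstein functions \cite[Chapter~3]{SSV}. Hence $Q^0(\cdot,s)$ is concave and
smooth on $(0,\infty)$. Being a locally uniform limit, $Q^0$ is also continuous
in $s$. Apply \eqref{eq:sandwich} with $j=\lfloor\varepsilon n\rfloor$ and let
$\varepsilon\downarrow0$. Whenever $s_n\to s$ and $x>0$, this gives
\begin{equation}\label{eq:density}
 n^\alpha q_{\lceil nx\rceil}(t_c+s_nn^{-\sigma})
 \longrightarrow\partial_xQ^0(x,s).
\end{equation}
So the convergence in (iv) is locally uniform, and its limit
$\mathcal F(s)=\partial_xQ^0(1,s)$ is continuous. By \eqref{eq:Qneg},
\begin{equation}\label{eq:Fneg}
 \mathcal F(s)=2a_0^{-1}|s|^\beta\phi\bigl(|s|^\nu/a_0\bigr)>0
 \qquad\text{for }s<0 .
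\end{equation}
Since $\mathcal F$ is non-decreasing, it is positive everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(i)}]
The statement on $\xi$ follows from Proposition~\ref{prop:xi} and
\eqref{eq:a}. For the moments, write
\[
 \E X_t^r=\sum_k\bigl(k^r-(k-1)^r\bigr)q_k(t)=m\,\E[K^r-(K-1)^r],
\]
and note that $ma^{r-1}\asymp a^{r-\alpha}$. Since $q_k(t)\le Ck^{-\alpha}$,
the terms with $k\le\varepsilon a$ contribute $O((\varepsilon a)^{r-\alpha})$.
Lemma~\ref{lem:moments} gives uniform integrability for large $k/a$. By
Proposition~\ref{prop:profile},
$\E X_t^r\sim r\,ma^{r-1}\E_\Phi K^{r-1}$, with a finite positive constant.
\end{proof}

\section{Postcritical asymptotics}\label{sec:post}

The first lemma is the dyadic argument of \cite[Proposition~5.1]{H}, applied
with the true critical exponent.

\begin{lemma}\label{lem:explode}
For $t\ge t_c$, $u>0$ and $k\ge1$, one has
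$\theta(t+u)\ge q_k(t)\,(1-Ck^{-\sigma}/u)$.
\end{lemma}

\begin{proof}
Above $t_c$, while the endpoint lies in $[y,2y)$, grafts of length at least
$2y$ occur at rate at least $yq_{2y}(t_c)\ge cy^\sigma$. Each of them takes the
endpoint out of this interval. Sum over $y=2^jk$, $j\ge0$. Given $X_t\ge k$,
the level increment needed to reach infinity has mean at most $Ck^{-\sigma}$.
Markov's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(iii)}]
Let $v(x)=\partial_xQ^0(x,1)$. This function is non-increasing, and it is
positive because $v(x)\ge\partial_xQ^0(x,0)$. Put $c_4=v(\infty)$. From
$\theta\le q_{\lceil nx\rceil}$ and \eqref{eq:density} with $n=s^{-\nu}$, we get
\[
 \limsup_{s\downarrow0}s^{-\beta}\theta(t_c+s)\le c_4 .
\]
Lemma~\ref{lem:explode}, with $t=t_c+n^{-\sigma}$, $u=\varepsilon n^{-\sigma}$
and $k=\lceil nx\rceil$, gives
\[
 \liminf_{s\downarrow0}s^{-\beta}\theta(t_c+s)
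 \ge(1+\varepsilon)^{-\beta}v(x)\bigl(1-Cx^{-\sigma}/\varepsilon\bigr).
\]
The right side is positive for large $x$, so $c_4>0$. Letting $x\to\infty$ and
then $\varepsilon\downarrow0$ proves $\theta(t_c+s)\sim c_4s^\beta$.

Next put $\chi(t)=\E[X_t+1;X_t<\infty]$, and let $t_c<t_0<t$. Each graft after
level $t_0$ is infinite with probability at least $\theta(t_0)>0$. So only
finitely many grafts occur between $t_0$ and the first infinite one, and the
endpoint cannot explode by accumulation. Compensation gives
$\theta(t)-\theta(t_0)=\int_{t_0}^t\theta\chi$, which is the ``beta equation''
of \cite{M}. Therefore, for each $\varepsilon>0$,
\begin{equation}\label{eq:chiint}
 \int_s^{(1+\varepsilon)s}\chi(t_c+u)\,du
 =\log\frac{\theta(t_c+(1+\varepsilon)s)}{\theta(t_c+s)}
 \longrightarrow\beta\log(1+\varepsilon)\qquad(s\downarrow0).
\end{equation}

To remove the integral, let $\chi_N(t)=\E[(X_t+1)\wedge N;X_t<\infty]$. The
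quantity under the expectation can increase only when $X_t+1<N$ and the graft
$X'$ is finite. It then increases by at most $X'\wedge N$. Hence
$\chi_N(t)\le\chi_N(t_0)+\int_{t_0}^t\chi_N^2$, which implies
$1/\chi_N(t)\ge1/\chi_N(t_0)-(t-t_0)$. Let $N\to\infty$ and put
$\omega(s)=1/\chi(t_c+s)$. We find that $\omega(s)+s$ is non-decreasing.

Thus $\omega\ge\omega(s)-\varepsilon s$ on $[s,(1+\varepsilon)s]$, and
$\omega\le\omega(s)+\varepsilon s$ on $[s/(1+\varepsilon),s]$. Applying
\eqref{eq:chiint} on these two intervals gives
\[
 \frac{\varepsilon}{(1+\varepsilon)\beta\log(1+\varepsilon)}-\varepsilon
 \le\liminf_{s\downarrow0}\frac{\omega(s)}s
 \le\limsup_{s\downarrow0}\frac{\omega(s)}s
 \le\frac{\varepsilon}{\beta\log(1+\varepsilon)}+\varepsilon .
\]
Letting $\varepsilon\downarrow0$ yields $\chi(t_c+s)\sim\beta/s$. The mean in
(iii) differs from $\chi$ by at most one.
\end{proof}

\section{The value of the exponent}\label{sec:value}

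Let $\pi\ne\delta_\infty$ be a probability measure on $(0,\infty]$ whose
support is bounded away from zero. We view it as a mixture of exponential laws,
with $\lambda=\infty$ standing for $K=0$. For $z\ge0$, put
\[
 g(z)=\int\frac{\pi(d\lambda)}{z+\lambda},\qquad
 g^{(2)}(z)=\iint\frac{\pi(d\lambda)\pi(d\lambda')}{z+\lambda+\lambda'},\qquad
 \psi(z)=zg(z),
\]
and
\[
 \mathcal R_\pi(z)=\frac{g(z)-2zg(z)^2+g^{(2)}(z)}{\psi'(z)} .
\]
Here $\psi(z)=1-\E e^{-zK}$ and $zg^{(2)}(z)=1-\E e^{-z(K\wedge K')}$. Under
\eqref{eq:flow}, therefore, $\dot\psi=\psi-2\psi^2+zg^{(2)}$. For the solution
$S_\tau\Phi$, we also have $\dot\psi=\nu z\psi'$ at $\tau=0$. Hence
\begin{equation}\label{eq:Rconst}
 \mathcal R_{\pi_*}\equiv\nu .
\end{equation}
The next result is a nonlinear analogue of the Collatz--Wielandt bounds for a
Perron eigenvalue.

\begin{proposition}[Comparison with finite mixtures]\label{prop:CW}
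Let $\pi$ have finite support. If $\pi(\{\infty\})=0$, then
$\nu\le\mathcal R_\pi(z)$ for some $z\ge0$. If $0<\pi(\{\infty\})<1$, then
$\nu\ge\mathcal R_\pi(z)$ for some $z\ge0$.
\end{proposition}

\begin{proof}
Take $(\pi_1,\pi_2)=(\pi_*,\pi)$ in the first case and
$(\pi_1,\pi_2)=(\pi,\pi_*)$ in the second. In both cases $\psi_2$ is an
increasing bijection from $[0,\infty)$ onto $[0,1)$. The function
\[
 b(z)=\psi_2^{-1}(\psi_1(z))/z
\]
is positive and continuous on $[0,\infty)$, with $b(0)=g_1(0)/g_2(0)$.

We check that $b(z)\to0$ as $z\to\infty$. In the second case this holds because
$\sup\psi_1<1$. In the first case $1-\psi_2(z)\sim c/z$, whereas
$z(1-\psi_1(z))\to\phi(0+)$. This limit is infinite by \eqref{eq:Fneg}, since
$\mathcal F(0-)>0$.

So $b$ attains its maximum at some $z_0$. Dilating $\pi_2$ does not change the
range of $\mathcal R_{\pi_2}$, and we may thus assume $b(z_0)=1$. Then
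$g_1\le g_2$ on $[0,\infty)$, with equality at $z_0$. Moreover
$\psi_1'(z_0)=\psi_2'(z_0)$: by tangency if $z_0>0$, and because
$\psi_i'(0)=g_i(0)$ if $z_0=0$. Finally,
\[
 g_1^{(2)}(z)=\int g_1(z+\lambda)\,\pi_1(d\lambda)
 \le\int g_2(z+\lambda)\,\pi_1(d\lambda)
 =\int g_1(z+\lambda)\,\pi_2(d\lambda)\le g_2^{(2)}(z).
\]
Hence $\mathcal R_{\pi_1}(z_0)\le\mathcal R_{\pi_2}(z_0)$, and
\eqref{eq:Rconst} concludes the proof.
\end{proof}

One finite atom already gives good bounds. For
$\pi=w\delta_1+(1-w)\delta_\infty$,
\[
 \mathcal R_\pi(z)=1+(1-w)z+\frac w{z+2}\ge2w-1+2\sqrt{w(1-w)} .
\]
The choice $w=1$ gives $\nu\le3/2$, and $w=(2+\sqrt2)/4$ gives
$\nu\ge\sqrt2$. Thus $0.2928<\alpha\le1/3$. Three finite atoms give the bounds
in Theorem~\ref{thm:main}.

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Take
\begin{align*}
 \pi_-&=0.723\,\delta_1+0.167\,\delta_3+0.09\,\delta_{15}+0.02\,\delta_\infty,
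 &\nu_-&=10/7,\\
 \pi_+&=0.725\,\delta_1+0.165\,\delta_3+0.11\,\delta_{18},
 &\nu_+&=1.4295 .
\end{align*}
For each measure, let $\lambda_1,\lambda_2,\lambda_3$ be its finite atoms, and
form the polynomial
\[
 P_\pm(z)=\bigl(g-2zg^2+g^{(2)}-\nu_\pm\psi'\bigr)(z)\,
 \prod_{i}(z+\lambda_i)^2\prod_{i\le j}(z+\lambda_i+\lambda_j).
\]
On $[0,\infty)$ it has the sign of $\mathcal R_{\pi_\pm}-\nu_\pm$. Expansion
gives the following coefficients. The decimals are exact.
\[
\begin{array}{c|r|r}
 &7P_-&-P_+\\ \hline
 1      & 1006439.904      & 25740.1152\\
 z      & 96518.628        & 2315273.0904\\
 z^2    & 3597400.48608    & 1166120.469\\
 z^3    & -2204343.354312  & 2517717.681\\
 z^4    & 2555080.275456   & 372652.11675\\
 z^5    & 1871282.389848   & 83190.0732\\
 z^6    & 281407.386464    & 136986.1831\\
 z^7    & 5769.689568      & 35542.27775\\
 z^8    & -165.403376      & 3115.47155\\
 z^9    & 89.9252          & 111.05765\\
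 z^{10} & 7.19808          & 1.3744\\
 z^{11} & 0.1372           & 0
\end{array}
\]
The second column shows that $P_+<0$ on $[0,\infty)$. In the first column, the
terms of degrees $2,3,4$ form $z^2$ times a quadratic with negative
discriminant. The terms of degrees $7,8,9$ form $z^7$ times another such
quadratic. All other coefficients are positive, so $P_->0$ on $[0,\infty)$.

Proposition~\ref{prop:CW} now gives $10/7<\nu<1.4295$. Together with
Corollary~\ref{cor:fixed} and Sections~\ref{sec:crit} and~\ref{sec:post}, this
proves Theorem~\ref{thm:main}.
\end{proof}

\end{document}
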